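\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\op}{\operatorname}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Vect}{\op{Vect}}
\newcommand{\Gr}{\op{Gr}}
\newcommand{\GL}{\op{GL}}
\newcommand{\SL}{\op{SL}}
\newcommand{\Spa}{\op{Spa}}
\newcommand{\Spd}{\op{Spd}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\bQp}{\breve{\mathbb Q}_p}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
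\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Vector bundles on $\Bun_G$ of the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, and let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve. We classify vector bundles of every rank on $\Bun_G$, and on the relative curve over $\Bun_G$. On each connected component, they are equivalent to those continuous representations of the automorphism group of the semistable point which are algebraic on the simply connected cover of its derived group. This computes the Picard group of $\Bun_G$ and determines all morphisms $\Bun_G\to\Bun_H$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

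This paper determines the vector bundles on the stack $\Bun_G$ of Fargues and Scholze. There are two natural kinds of vector bundles on this stack, and the answer takes the same form for both.

\smallskip

We begin with the corresponding questions for an algebraic curve.

\subsection{Algebraic curves}

\subsubsection{} Let $G$ be a simple, simply connected group. The stack of $G$-bundles on a smooth projective curve has Picard group $\mathbb Z$, by work of Kumar--Narasimhan--Ramanathan \cite{KNR94}, Laszlo--Sorger \cite{LS97} and Faltings \cite{Fa03}, among others. This is proved by pulling line bundles back to the affine Grassmannian. The determinant of cohomology provides nontrivial examples.

\smallskip

A second classical question asks for the isomorphisms between moduli spaces of bundles. It is answered by Torelli-type theorems; see \cite{Fr21} for general structure groups.

\subsection{The Fargues--Fontaine curve}

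\subsubsection{} From now on, $G$ is a connected reductive group over $\Qp$. Groups over finite extensions of $\Qp$ are included, since Weil restriction does not change the stack below.

\smallskip

To a perfectoid space $S$ over $\overline{\mathbb F}_p$ one attaches the relative Fargues--Fontaine curve $X_S$. The v-stack $\Bun_G$ sends $S$ to the groupoid of $G$-bundles on $X_S$. Its $\ell$-adic sheaves form the automorphic side of the geometrization of the local Langlands correspondence \cite{FS21}. We are concerned with coherent coefficients instead.

\subsubsection{} Fix a complete, algebraically closed extension $C$ of $\bQp$. A small v-stack $Y$ over $*:=\Spd\overline{\mathbb F}_p$ carries two categories of vector bundles.
\begin{enumerate}[(a)]
\item The category $\Vect(Y_C)$ consists of vector bundles on $Y_C:=Y\times\Spd C$, for the untilted structure sheaf. On a smooth rigid space, such objects are the generalized representations of the $p$-adic Simpson correspondence \cite{Fa05}, \cite{He22}.
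\item The category $\Bun_{\FF}(Y)$ consists of vector bundles on the relative curve over $Y$, that is, of compatible systems of vector bundles on $X_S$ for all $S\to Y$.
\end{enumerate}
An untilt of $S$ defines a divisor $\infty$ of $X_S$. Restriction to $\infty$ is a functor $\Bun_{\FF}(Y)\to\Vect(Y_C)$.

\subsubsection{} Ansch\"utz \cite{An16} raised the general problem of describing $\Bun_{\FF}(Y)$ for particular $Y$. He proved that $\Bun_{\FF}(*)$ is the category of isocrystals, and that $\Bun_{\FF}([*/\Gamma])$ consists of isocrystals with a continuous $\Gamma$-action when $\Gamma$ is locally profinite. For the v-sheaves attached to perfect schemes, see \cite{GIZ23}.

\smallskip

The semistable locus $\Bun_G^{\sst}$ is a disjoint union of classifying stacks, so it is covered by Ansch\"utz's theorem. For the whole of $\Bun_G$, we know of no earlier description of either category, even in rank one. One has to decide which representations extend across the unstable strata, and in how many ways. These strata can have codimension one. Moreover, the standard charts of $\Bun_G$ are built from non-minuscule Schubert cells, which are not rigid spaces.

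\subsection{The classification}

\subsubsection{} Let $\Bun_G^{\circ}$ be the connected component of the trivial bundle. Its semistable locus is $[*/G(\Qp)]$. It suffices to treat this component, because every component of $\Bun_G$ is isomorphic to $\Bun^\circ_{G_b}$ for an inner form $G_b$ of $G$.

\smallskip

Let $G_{\scn}$ be the simply connected cover of the derived group. Consider a continuous, finite-dimensional representation of $G(\Qp)$ over $C$ or $\bQp$. We call it \emph{essentially algebraic} if its pullback to $G_{\scn}(\Qp)$ comes from an algebraic representation of $G_{\scn}$ over that field.

\subsubsection{Main result} The following statement is proved as Theorem \ref{thm-main} below.

\begin{thmx}
\label{thmx-main}
Restriction to the trivial $G$-bundle defines tensor equivalences:
\begin{enumerate}[(a)]
\item from $\Vect(\Bun^{\circ}_{G,C})$ to essentially algebraic representations of $G(\Qp)$ on $C$-vector spaces;
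\item from $\Bun_{\FF}(\Bun^{\circ}_G)$ to essentially algebraic representations of $G(\Qp)$ on isocrystals.
\end{enumerate}
\end{thmx}

\noindent
There is no restriction on $G$ or $p$. In particular, we obtain the Picard group.

\begin{corx}
\label{corx-pic}
The Picard group of $\Bun^\circ_{G,C}$ is the group of continuous characters $G(\Qp)\to C^\times$ which are trivial on the image of $G_{\scn}(\Qp)$.

If $G$ is semisimple and simply connected, then the fiber at $\infty$ of the universal $G$-bundle defines an equivalence $\op{Rep}(G_C)\xrightarrow{\sim}\Vect(\Bun_{G,C})$, and every line bundle on $\Bun_{G,C}$ is trivial.
\end{corx}

\noindent
Thus the determinant of cohomology has no counterpart on $\Bun_{G,C}$.

\subsubsection{} Part (b) of Theorem \ref{thmx-main} lets us list the morphisms between the stacks $\Bun_G$. Let $H$ be another connected reductive group over $\Qp$. For $b\in H(\bQp)$, write $H_b$ for the automorphism group of the associated $H$-isocrystal. It is a reductive group over $\Qp$.

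\begin{thmx}
\label{thmx-maps}
The groupoid of morphisms $\Bun_G^\circ\to\Bun_H$ over $*$ is equivalent to the groupoid of pairs $(b,f)$, where $b$ is an $H$-isocrystal and $f:G(\Qp)\to H_b(\Qp)$ is a continuous homomorphism whose pullback to $G_{\scn}(\Qp)$ comes from a homomorphism of $\Qp$-groups $G_{\scn}\to H_b$.

If $G$ and $H$ are semisimple and simply connected, then every isomorphism $\Bun_G\xrightarrow{\sim}\Bun_H$ comes from an isomorphism $G\xrightarrow{\sim}H$, unique up to conjugation by $H(\Qp)$.
\end{thmx}

\noindent
For example, consider a rule which turns rank $n$ bundles $\cE$ on $X_S$ with trivialized determinant into vector bundles on $X_S$, compatibly with isomorphisms and with base change in $S$. Every such rule is a finite direct sum of the rules $\cE\mapsto\mathbf S(\cE)\otimes\cO(\lambda)$, for Schur functors $\mathbf S$ and slopes $\lambda\in\mathbb Q$.

\subsection{Strategy of the proof}

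\subsubsection{} As for an algebraic curve, we study a bundle on $\Bun_G$ through its pullback to the affine Grassmannian. The argument has four steps, which we list along with their antecedents.

\smallskip

\textbf{Step 1:} the diamonds $\B_n=B_{\mathrm{dR}}^+/\xi^n$. We show that functions on a ball in $\B_n^d$ factor through Fontaine's map $\theta$, and that a vector bundle on such a ball becomes trivial on a small ball in $\B_{n+1}^d$. For $n=1$, the second statement is a form of the local $p$-adic Simpson correspondence \cite{Fa05}, with $\B_2\to\B_1$ in the role of the Higgs--Tate torsor of \cite{AGT16}. Jets over $B_{\mathrm{dR}}^+$ also appear in Howe's treatment of period sheaves \cite{Ho25}. Our proof is an induction on $n$ which uses Tate--Sen decompletion in the form given by Berger--Colmez \cite{BC08}. This occupies \S\ref{sec-local}.

\smallskip

\textbf{Step 2:} local triviality. We cover $\Bun_{G,C}$ by quotients $K\backslash D$, where $D$ is a small ball in $G(\B_n)$ and $K$ is a compact open subgroup of $G(\Qp)$. Step 1 makes a given bundle free on $D$. We then find a $K$-invariant basis by analytic continuation of orbit maps, a device familiar from the theory of locally analytic vectors \cite{BC16}.

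\smallskip

\textbf{Step 3:} extension of sections. Functions on the semistable part of $K\backslash D$ turn out to be locally constant. That part is connected, by the cohomological dimension argument of Hansen \cite{Ha21} and Gleason--Louren\c co \cite{GL22}. Hence sections extend, and restriction is fully faithful. Steps 2 and 3 are carried out in \S\ref{sec-extension}.

\smallskip

\textbf{Step 4:} the essential image, treated in \S\ref{sec-main}. To construct bundles, we pass to a $z$-extension and then use the map to the torus $G/G_{\der}$. Tao--Zhao \cite[\S3]{TZ19} make the same two reductions for factorization line bundles. To exclude all other representations, we must rule out the finite quotients of anisotropic groups, which we do with a Hecke correspondence.

\subsection{Notations and conventions}

\subsubsection{} We use the language of diamonds \cite{Sc17}. Cohomological smoothness refers to a fixed prime $\ell\neq p$. A locally profinite set and its associated v-sheaf are denoted by the same letter.

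\subsubsection{} We view v-stacks over $\Spd C$ as stacks on perfectoid spaces over $C$, with structure sheaf $\cO$. Vector bundles satisfy v-descent, and on an affinoid perfectoid space they are finite projective modules \cite[Lemma 17.1.8]{SW20}. The category $\Bun_{\FF}(Y)$ also satisfies v-descent \cite[Proposition II.2.1]{FS21}. On a smooth rigid space, the sections of $\cO$ are the analytic functions \cite[Proposition 10.2.3]{SW20}.

\subsubsection{} A section of a vector bundle is zero if it vanishes at all geometric points, and its vanishing locus is closed. So invariance and descent conditions for sections can be tested on geometric points, and two sections which agree on a dense open subset are equal. We use these facts without comment.

\medskip

\section{Vector bundles on $B_{\mathrm{dR}}^+/\xi^n$}
\label{sec-local}

In this section, we study functions and vector bundles on balls in $B_{\mathrm{dR}}^+/\xi^n$. The group $G$ plays no role yet.

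\subsection{Balls}

\subsubsection{} Fix a generator $\xi$ of the kernel of $\theta:W(\cO_C^\flat)\to\cO_C$. For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $C$, put:
$$
\A_n(S):=W(R^{\flat+})/\xi^n,\qquad \B_n(S):=\A_n(S)[1/p].
$$
Thus $\A_0=0$, and $\A_1=\cO^+$ is the closed unit disc. For $n\ge1$, multiplication by $\xi$ identifies $\A_{n-1}$ with the kernel of $\theta:\A_n\to\A_1$, and likewise for $\B_n$. The sheaf $\B_n$ is a separated, locally spatial diamond, and $\A_n$ is a quasi-compact open subgroup.

\subsubsection{}
\label{sec-tube}
Let $U\subset\B_n^d$ be open, and let $U'\subset U$ be a $C$-point or a quasi-compact open. Then
$$
U'+p^m\A_n^d\subset U\quad\text{for }m\gg0.
$$
Indeed, the quasi-compact opens $U'\times p^m\A_n^d$ of the spatial diamond $U'\times\A_n^d$ have intersection $U'\times\{0\}$. By compactness of the constructible topology, one of them lies in the preimage of $U$.

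\subsubsection{} Fix a generator $\epsilon$ of $\Zp(1)\subset\cO_C^\flat$, and put $c:=\theta(([\epsilon]-1)/\xi)$. This is a nonzero element of $\cO_C$. For $a\in\Zp$ we have:
\begin{equation}
\label{eq-epsilon}
\theta\Big(\frac{[\epsilon^a]-1}{\xi}\Big)=ac,\qquad\qquad \frac{[\epsilon^a]-1}{\xi}\in(p,\xi)^M\quad\text{if }a\in p^M\Zp.
\end{equation}
The second formula holds because $(w^p-1)/(w-1)\equiv p$ modulo $\xi$ whenever $w\equiv1$ modulo $\xi$. Note that $(p,\xi)^M$ maps into $p^m\A_n$ once $M\ge m+n$.

\subsection{Functions}

\begin{prop}
\label{prop-functions}
Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $C$, and let $n_1,\dots,n_d\ge1$. Then
$$
\cO(S\times\A_{n_1}\times\cdots\times\A_{n_d})=R\langle y_1,\dots,y_d\rangle,
$$
where $y_i$ is obtained by applying $\theta$ to the $i$th coordinate.
\end{prop}

\begin{proof}
Suppose first that all $n_i=1$. The perfectoid polydisc over $S$ is a v-cover of $S\times\A_1^d$, whose geometric fibers are the orbits of $\Zp(1)^d$. The claim follows by taking invariants in $R\langle y_1^{1/p^\infty},\dots,y_d^{1/p^\infty}\rangle$.

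It remains to show that every function $f$ factors through $\theta$. This can be tested on geometric points, one coordinate at a time. So we may assume $d=1$, and we write $n=n_1$.

Let $n=2$. Pull $f$ back along the v-cover $\cO^{\flat+}\times\A_1\to\A_2$, $(z,y)\mapsto[z]+\xi y$. Writing $z$ also for the function $z^\sharp$, we obtain $F\in R\langle z^{1/p^\infty},y\rangle$ by the case already treated. By \eqref{eq-epsilon}, it satisfies:
$$
F(\epsilon^az,y)=F(z,y+acz),\qquad a\in\mathbb Z.
$$
Decompose $F=\sum_\alpha F_\alpha$ according to the class $\alpha\in\mathbb Z[1/p]/\mathbb Z$ of the exponent of $z$. Both substitutions preserve this decomposition, and the first one fixes $F_\alpha$ when $a\alpha=0$. Hence $F_\alpha(z,y+p^jcz)=F_\alpha(z,y)$ for all large $j$. Dividing the difference by $p^j$ and letting $j\to\infty$, we find $cz\cdot\partial_yF_\alpha=0$. Therefore $F$ is independent of $y$, as required.

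Let $n\ge3$. For each geometric point $(s,x)$, the function $y\mapsto f(s,x+\xi y)$ on $\A_{n-1}$ depends only on $\theta(y)$, by induction. So $f$ descends to $S\times\A_2$, and the previous case applies.
\end{proof}

\begin{rem}
Here it matters that the local field has characteristic zero. In equal characteristic, the analogue of $\B_n$ is an $n$-dimensional affine space.
\end{rem}

\subsubsection{} We shall also need a substitute for the identity theorem.

\begin{lem}
\label{lem-identity}
Let $U\subset\A_n^d$ be open and $f\in\cO(U)$. Suppose that $f$ is constant in a neighborhood of each $C$-point of $U$. Then $f$ is a locally constant function $|U|\to C$.
\end{lem}

\begin{proof}
We may assume that $U$ is quasi-compact. By \S\ref{sec-tube}, it is stable under translation by some $p^m\A_n^d$. Proposition \ref{prop-functions} then shows that $f$ is invariant under $p^m\xi\A_n^d$.

Let $\mathbb D_\infty=(\cO^{\flat+})^{nd}$ be the perfectoid polydisc with coordinates $z_{ij}$, and consider the v-cover:
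$$
\tau:\mathbb D_\infty\to\A_n^d,\qquad (z_{ij})\mapsto\Big(\sum_{j=0}^{n-1}[z_{ij}]\xi^j\Big)_{1\le i\le d}.
$$
Take $M\ge m+n$. By \eqref{eq-epsilon}, the group $p^M\Zp(1)^{nd}$ preserves $\tau^{-1}(U)$ and fixes $f\circ\tau$. Its orbits are the geometric fibers of the open v-cover $\mathbb D_\infty\to\mathbb D_M$, where $\mathbb D_M$ is the rigid polydisc with coordinates $z_{ij}^{1/p^M}$. Hence $f\circ\tau$ comes from an analytic function on an open subset of $\mathbb D_M$.

Every classical point of $\mathbb D_M$ lifts to a $C$-point of $\mathbb D_\infty$. So this analytic function is constant near each classical point, and therefore on each connected affinoid. Thus $f\circ\tau$ is locally constant. The same holds for $f$, since a v-cover induces a quotient map of topological spaces.
\end{proof}

\subsection{Local triviality}

\subsubsection{} A v-vector bundle on a rigid disc need not be trivial on any smaller disc. The next result says that one more power of $\xi$ removes this obstruction, for every $n$.

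\begin{prop}
\label{prop-trivial}
Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $C$, and let $n_1,\dots,n_d\ge0$. Let $\cV$ be a vector bundle on $S\times\prod_i\A_{n_i}$ whose restriction to $S\times\{0\}$ is free of rank $r$. Then the pullback of $\cV$ to $S\times\prod_ip^m\A_{n_i+1}$ is free for $m\gg0$.
\end{prop}

We argue by induction on $\sum_in_i$, for all $S$ at once. If the sum is zero, there is nothing to prove. So assume $n:=n_1\ge1$, and put $\A':=\prod_{i\ge2}\A_{n_i+1}$.

\subsubsection{A toric cover} Let $T:=\Spa C\langle z^{\pm1/p^\infty}\rangle$ be the group of units of $\cO^{\flat+}$. Consider:
$$
\pi:T\times\A_n\to\A_{n+1}^\times,\qquad(z,y)\mapsto[z](1+\xi y).
$$
It identifies $T\times\A_n$ with the sheaf of pairs $(z,w)$ such that $z^\sharp=\theta(w)$. So $\pi$ is a $\Zp(1)$-torsor. The element $\epsilon^a$ acts by:
\begin{equation}
\label{eq-action}
z\mapsto\epsilon^az,\qquad y\mapsto[\epsilon^{-a}]y+\frac{[\epsilon^{-a}]-1}{\xi}.
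\end{equation}
In particular, it sends $\theta(y)$ to $\theta(y)-ac$. For $j\ge0$, let $\cV_j$ be the pullback of $\cV$ along the map
$$
S\times T\times\A_n\times\A'\to S\times\A_{n+1}\times\A',\qquad(s,z,y,y')\mapsto\big(s,\,p^j(\pi(z,y)-1),\,y'\big),
$$
followed by truncation. This is a $\Zp(1)$-equivariant bundle.

\subsubsection{Proof of Proposition \ref{prop-trivial}} We shall find an invariant basis of $\cV_j$ on a suitable open subset.

\smallskip

\textbf{Step 1:} a basis. The class of $\xi y$ modulo $\xi^n$ depends only on $y$ modulo $\xi^{n-1}$. Hence $\cV_j$ is pulled back from
$$
(S\times T)\times\A_{n-1}\times\prod_{i\ge2}\A_{n_i}.
$$
We claim that its restriction to the zero section $S\times T$ is free for $j\gg0$. To see this, pull $\cV$ back to the affinoid perfectoid space $\Zp\times S\times T$ along $(a,s,z)\mapsto(s,a([z]-1),0)$. The result is described by a continuous family of idempotent matrices over $\cO(S\times T)$, indexed by $a\in\Zp$. The image is free for $a=0$, and nearby idempotents are conjugate. So it is free for $a=p^j$ with $j\gg0$.

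Fix such a $j$. By the induction hypothesis over the base $S\times T$, the bundle $\cV_j$ is free on
$$
Z:=S\times T\times p^m\A_n\times p^m\A'
$$
for some $m$. By Proposition \ref{prop-functions}, the ring of functions on $Z$ is
$$
\Lambda:=R\langle z^{\pm1/p^\infty},u,u'\rangle,\qquad u:=\theta(y)/p^m,\quad u':=\theta(y')/p^m.
$$
We equip it with the Gauss norm attached to the spectral norm of $R$.

For $M\ge m+n$, the group $\Gamma_M:=p^M\Zp(1)$ preserves $Z$, by \eqref{eq-epsilon} and \eqref{eq-action}. Its generator $\gamma:=\epsilon^{p^M}$ fixes $u'$ and sends $u$ to $u+h$, where $h:=-p^{M-m}c$. Let $P\in\GL_r(\Lambda)$ be the matrix of $\gamma$ in a fixed basis of $\cV_j|_Z$. The matrix of an element of $\Gamma_{m+n}$ depends continuously on that element, by Proposition \ref{prop-functions} over the base $\Gamma_{m+n}\times S\times T$. We may therefore choose $M$ so that:
$$
|P-1|\le|p|^3,\qquad |h|\le|p|^3.
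$$

\smallskip

\textbf{Step 2:} decompletion (compare \cite[\S3.2]{BC08}). There is an orthogonal, $\gamma$-stable decomposition $\Lambda=\Lambda_0\oplus\Lambda_1$. Here $\Lambda_0:=R\langle z^{\pm1/p^M},u,u'\rangle$, and $\Lambda_1$ is the completed sum of the spaces $z^\alpha R\langle u,u'\rangle$ with $\alpha\notin p^{-M}\mathbb Z$.

On each of the latter spaces, $\gamma$ acts as $\zeta t_h$, where $\zeta\ne1$ is a $p$-power root of unity and $t_h$ is the translation $u\mapsto u+h$. We have $|\zeta-1|\ge|p|$ and $\|t_h-1\|\le|p|^3$. Thus $1-\gamma$ is invertible on $\Lambda_1$, and its inverse has norm at most $|p|^{-1}$.

Write $P=1+P_0+P_1$ with $P_i\in M_r(\Lambda_i)$, and put $Q:=(1-\gamma)^{-1}P_1$. Then $|Q|\le|P_1|/|p|\le|p|^2$. Changing the basis by $1+Q$ replaces $P$ by
$$
(1+Q)^{-1}P\,\gamma(1+Q)=1+P_0+P',\qquad |P'|\le|p|\,|P_1|.
$$
The iteration of this procedure converges. Hence we may assume that $P\in\GL_r(\Lambda_0)$, still with $|P-1|\le|p|^3$.

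\smallskip

\textbf{Step 3:} an invariant basis. Put $R_0:=R\langle z^{\pm1/p^M},u'\rangle$. Now $\gamma$ acts $R_0$-linearly on $\Lambda_0^r=R_0\langle u\rangle^r$, by $(\gamma v)(u)=P(u)v(u+h)$, and $\|\gamma-1\|\le|p|^3$. For a standard basis vector $e$, the series
$$
E(a,u):=\exp(a\log\gamma)\,e
$$
therefore converges in $R_0\langle a,u\rangle^r$, and $|E-e|<1$. It equals $\gamma^ae$ for integers $a$. So the identity
$$
P(u)E(a,u+h)=E(a+1,u)
$$
holds for all integers $a$, and hence as an identity of power series. Define $\tilde e(u):=E(-u/h,u)$, an element of $R_0\langle u/h\rangle^r$. Then:
$$
(\gamma\tilde e)(u)=P(u)E(-u/h-1,u+h)=E(-u/h,u)=\tilde e(u).
$$
Since $|\tilde e-e|<1$, the $r$ sections $\tilde e$ form a basis of $\cV_j$ on the $\Gamma_M$-stable open subset $Z':=\{|u|\le|h|\}$ of $Z$. They are fixed by $\gamma$, and so by $\Gamma_M$ by continuity.

\smallskip

\textbf{Step 4:} descent. By Step 3, the pullback of $\cV$ to $Z'/\Gamma_M$ is free. The map
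$$
(T\times\A_n)/\Gamma_M\to\A_{n+1}^\times
$$
is the finite \'etale cover which extracts a $p^M$th root of $\theta(w)$. Near $w=1$, it has a section passing through the class of $(1,0)$. On the other hand, $Z'$ is the product of $S$ with an open neighborhood of $(1,0,0)$ in $T\times\A_n\times\A'$. Since $w\mapsto p^j(w-1)$ is an open immersion, the pullback of $\cV$ is free on the product of $S$ with an open neighborhood of $0$ in $\A_{n+1}\times\A'$. We conclude by \S\ref{sec-tube}. \qed

\medskip

\section{Extension across the unstable locus}
\label{sec-extension}

In this section, we prove that a section of a vector bundle over $\Bun_G^{\sst}$ extends uniquely to $\Bun_G$.

\subsection{Geometry of $\Bun_G$}

\subsubsection{}
\label{sec-facts}
We need the following results of Fargues--Scholze \cite{FS21}. Let $\Gr_G$ be the $B_{\mathrm{dR}}^+$-affine Grassmannian over $C$. Write $\Gr_\mu$ for its open Schubert cells, and put $L_nG:=G(\B_n)$.
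\begin{enumerate}[(a)]
\item The stack $\Bun_G$ has locally closed strata $\Bun_G^b$, indexed by $b\in B(G)$. A quasi-compact space maps to finitely many of them. The semistable locus is open, and it is the disjoint union of the stacks $[*/G_b(\Qp)]$ for basic $b$ (Theorem III.4.5).
\item The connected components are indexed by the Galois coinvariants $\pi_1(G)_{\op{Gal}}$, and each contains one basic point (Corollary IV.1.23). For basic $b$, there is an isomorphism $\Bun_G\cong\Bun_{G_b}$ taking $b$ to the trivial bundle (Corollary III.4.3).
\item The stack $\Bun_G$ is cohomologically smooth of dimension $0$. The stratum $\Bun_G^b$ is cohomologically smooth of dimension $-d_b$, where $d_b:=\langle2\rho,\nu_b\rangle$ is a positive integer unless $b$ is basic (Theorem IV.1.19 and Proposition IV.1.22).
\item The Beauville--Laszlo map $\Gr_G\to\Bun_{G,C}$ is $G(\Qp)$-invariant, and every $b$ is the image of a $C$-point (Proposition III.3.1). The maps $[G(\Qp)\backslash\Gr_\mu]\to\Bun_{G,C}$ are separated, representable in locally spatial diamonds, and cohomologically smooth (proof of Theorem IV.1.19).
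\item For $x\in\Gr_\mu(C)$ and $n\gg0$, the orbit map $L_nG\to\Gr_\mu$ is defined. It is a torsor under an iterated extension of a parabolic subgroup of $G_C$ by vector groups (\S VI.2), and so it is cohomologically smooth.
\end{enumerate}

\subsubsection{} By a \emph{chart}, we mean a separated, locally spatial diamond $Y$ over $C$, together with a separated, cohomologically smooth map to $\Bun_{G,C}$. We write $Y^b$ and $Y^{\sst}$ for the preimages of $\Bun_G^b$ and $\Bun_G^{\sst}$.

\begin{lem}
\label{lem-connected}
For every chart $Y$, the restriction $\op H^0(Y,\mathbb F_\ell)\to\op H^0(Y^{\sst},\mathbb F_\ell)$ is bijective. Consequently $Y^{\sst}$ is dense in $Y$, and it is connected if $Y$ is.
\end{lem}

\begin{proof}
Both sides define sheaves on $|Y|$, so we may assume that $Y$ is quasi-compact and of pure dimension $\delta$. We remove the finitely many non-basic strata one at a time, so that each is closed in the open subset $Y'$ which remains.

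Let $i:Y^b\to Y'$ be such a closed immersion. By \S\ref{sec-facts}(c), the diamonds $Y'$ and $Y^b$ are cohomologically smooth over $C$, of dimensions $\delta$ and $\delta-d_b$. The functor $\op Ri^!$ takes the dualizing complex of $Y'$ to that of $Y^b$. Hence $\op Ri^!\mathbb F_\ell$ is concentrated in degree $2d_b\ge2$. The cohomology of $Y'$ with support in $Y^b$ thus vanishes in degrees $0$ and $1$, and removing $Y^b$ does not change $\op H^0$.

Density follows by applying the result to all open subsets of $Y$.
\end{proof}

\subsection{Small charts}

\subsubsection{} Fix an embedding $G\subset\GL_N$ and a basis $X_1,\dots,X_d$ of the lattice $\op{Lie}(G)\cap M_N(\Zp)$. For $m\ge2$, define open subgroups:
$$
D_{n,m}:=L_nG\cap\big(1+p^mM_N(\A_n)\big),\qquad K_m:=G(\Qp)\cap\big(1+p^mM_N(\Zp)\big).
$$
The map $(x_i)\mapsto\exp(p^m\sum_ix_iX_i)$ is an isomorphism of diamonds $\A_n^d\xrightarrow{\sim}D_{n,m}$, which takes $\Zp^d$ onto $K_m$. By Proposition \ref{prop-functions}:
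\begin{equation}
\label{eq-tate}
\cO(D_{n,m})=C\langle y_1,\dots,y_d\rangle.
\end{equation}
In particular, $D_{n,m}$ is connected, and a function on $D_{n,m}$ which vanishes on $K_m$ is zero. By \S\ref{sec-tube}, the groups $D_{n,m}$ form a basis of neighborhoods of $1$ in $L_nG$.

\subsubsection{} Fix $x\in\Gr_\mu(C)$ and $n\gg0$. The profinite group $K_m$ acts freely on $D_{n,m}$ by left translation, and the quotient
$$
Y_{n,m}:=K_m\backslash D_{n,m}
$$
is a connected, separated, spatial diamond. The orbit map of $x$ gives a sequence of morphisms:
$$
Y_{n,m}\subset K_m\backslash L_nG\to[K_m\backslash\Gr_\mu]\to[G(\Qp)\backslash\Gr_\mu]\to\Bun_{G,C}.
$$
The middle arrow is separated and \'etale, and the other two are covered by \S\ref{sec-facts}(d) and (e). So $Y_{n,m}$ is a chart, whose image contains the image of $x$.

\begin{prop}
\label{prop-chart-free}
Let $\cV$ be a vector bundle on $\Bun_{G,C}$ and $x\in\Gr_\mu(C)$. Then the pullback of $\cV$ to $Y_{n,m}$ is free for suitable $n$ and $m$.
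\end{prop}

\begin{proof}
The pullback of $\cV$ to $L_nG$ is equivariant for left translation by $G(\Qp)$. Apply Proposition \ref{prop-trivial} to $D_{n,2}\cong\A_n^d$. After replacing $n$ by $n+1$, we find $m_0$ such that $\cV$ has a basis $e_1,\dots,e_r$ on $D_{n,m_0}$.

The group $K_{m_0}$ acts on the Banach space $\mathcal M:=\op H^0(D_{n,m_0},\cV)\cong C\langle y_1,\dots,y_d\rangle^r$. This action is continuous for the operator norm. Indeed, an element of $K_m$ changes each $y_i$ by a function of norm at most $|p|^{m-m_0}$. Moreover, the maps $k\mapsto k\cdot e_i$ are continuous, by Proposition \ref{prop-functions} over the base $K_{m_0}\times\Spa C$.

It follows that the action is analytic near the identity. Explicitly, put $k_i:=\exp(p^{m_1}X_i)$, with $m_1$ so large that $\|k_i-1\|\le|p|^2$ on $\mathcal M$. Then $(a_i)\mapsto k_1^{a_1}\cdots k_d^{a_d}$ is a system of local analytic coordinates on $G(\Qp)$, and this element acts on $\mathcal M$ as $\prod_i\exp(a_i\log k_i)$.

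Hence for $m\gg0$, the orbit map $K_m\to\mathcal M$, $k\mapsto k\cdot e_i$, is a power series in the coordinates of $K_m\cong\Zp^d$, with coefficients tending to zero in $\mathcal M$. Restrict these coefficients to $D_{n,m}$, and replace the variables by the functions $y_1,\dots,y_d$ of \eqref{eq-tate} on $D_{n,m}$. We obtain a section $\tilde e_i$ of $\cV$ on $D_{n,m}$, whose value at $k\in K_m$ is:
$$
\tilde e_i(k)=(k\cdot e_i)(k)=k\big(e_i(1)\big).
$$
For $k'\in K_m$, this formula shows that $k'\cdot\tilde e_i-\tilde e_i$ vanishes on $K_m$. By \eqref{eq-tate}, it is zero. So the sections $\tilde e_i$ descend to $Y_{n,m}$. They form a basis at the identity, and therefore everywhere once $m$ is increased.
\end{proof}

\begin{prop}
\label{prop-chart-functions}
Every function on $Y_{n,m}^{\sst}$ is constant.
\end{prop}

\begin{proof}
Such a function is a $K_m$-invariant function $f$ on the preimage $U\subset D_{n,m}$ of $Y_{n,m}^{\sst}$. Let $g$ be a $C$-point of $U$, and choose $m'\ge m$ with $D_{n,m'}\cdot g\subset U$. The function $g'\mapsto f(g'g)$ on $D_{n,m'}$ is constant on $K_{m'}$, so it is constant by \eqref{eq-tate}.

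Lemma \ref{lem-identity} now shows that $f$ is locally constant on $U$, hence on $Y_{n,m}^{\sst}$. The latter is connected by Lemma \ref{lem-connected}.
\end{proof}

\subsection{The extension theorem}

\begin{thm}
\label{thm-extension}
For every vector bundle $\cV$ on $\Bun_{G,C}$, restriction is a bijection:
$$
\op H^0(\Bun_{G,C},\cV)\xrightarrow{\sim}\op H^0(\Bun^{\sst}_{G,C},\cV).
$$
\end{thm}

\begin{proof}
For each $b\in B(G)$, choose a $C$-point of $\Gr_G$ above $b$. Let $Y_b$ be a chart through this point as in Proposition \ref{prop-chart-free}. The maps $Y_b\to\Bun_{G,C}$ are universally open \cite[Proposition 23.11]{Sc17} and jointly surjective on points. So they form a v-cover \cite[Lemma 12.11]{Sc17}. Injectivity follows, since $Y_b^{\sst}$ is dense in $Y_b$.

Let $s$ be a section on $\Bun_{G,C}^{\sst}$. In a basis of $\cV|_{Y_b}$, its coordinates are functions on $Y_b^{\sst}$. They are constant by Proposition \ref{prop-chart-functions}, so $s$ extends to a section $s_b$ on $Y_b$. The fiber product of $Y_b$ and $Y_{b'}$ over $\Bun_{G,C}$ is again a chart. The pullbacks of $s_b$ and $s_{b'}$ agree on its semistable locus, which is dense by Lemma \ref{lem-connected}. Hence they agree, and the sections $s_b$ descend to $\Bun_{G,C}$.
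\end{proof}

\subsubsection{} The corresponding statement on the relative curve follows by descent.

\begin{cor}
\label{cor-extension}
For every $\cE\in\Bun_{\FF}(\Bun_G)$, the global sections of $\cE$ over $\Bun_G$ and over $\Bun_G^{\sst}$ coincide.
\end{cor}

\begin{proof}
In this proof, we take $C$ to be the completed algebraic closure of $\bQp$, with Galois group $I$. Write $X_S=\widetilde X_S/\varphi^{\mathbb Z}$ as usual. The base change $\widetilde X_S\times_{\bQp}C$ is a perfectoid space which represents $S\times\Spd C$ \cite[\S II.1]{FS21}. As $S\to\Bun_G$ varies, the pullbacks of $\cE$ to these spaces define an $I$-equivariant vector bundle $\cV$ on $\Bun_{G,C}$.

For a Banach space $B$ over $\bQp$, we have $(B\widehat\otimes C)^I=B$ by the Ax--Sen--Tate theorem. Applying this to the sections of $\cE$ on affinoid opens of $\widetilde X_S$, we obtain for every open substack $\mathcal U\subset\Bun_G$:
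$$
\op H^0(\mathcal U_C,\cV)^I=\lim_{S\to\mathcal U}\op H^0(\widetilde X_S,\cE).
$$
The sections of $\cE$ over $\mathcal U$ are the $\varphi$-invariants of the right-hand side. The claim thus follows from Theorem \ref{thm-extension}.
\end{proof}

\medskip

\section{The main theorem}
\label{sec-main}

In this section, we determine which representations extend to $\Bun_G$, and we deduce the results stated in the introduction.

\subsection{Statement and reduction}

\subsubsection{} Let $\cC(Y)$ stand for either $\Vect(Y_C)$ or $\Bun_{\FF}(Y)$, and let $L$ be $C$ or $\bQp$ accordingly. In both cases, $\cC(Y)$ is an idempotent complete, rigid tensor category which satisfies v-descent in $Y$.

The category $\cC(*)$ consists of finite-dimensional $C$-vector spaces, respectively of isocrystals. For a locally profinite group $\Gamma$, the category $\cC([*/\Gamma])$ consists of objects of $\cC(*)$ with a continuous $\Gamma$-action. In the first case this is v-descent, and in the second it is \cite[Theorem 1.1 and \S4]{An16}. We call these objects \emph{representations} of $\Gamma$.

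\begin{thm}
\label{thm-main}
The restriction functor $\cC(\Bun_G^\circ)\to\cC([*/G(\Qp)])$ is fully faithful. Its essential image consists of the essentially algebraic representations.
\end{thm}

\subsubsection{}
\label{sec-closure}
Full faithfulness follows by applying Theorem \ref{thm-extension} and Corollary \ref{cor-extension} to internal Hom's. Let us say that a representation \emph{extends} if it lies in the essential image. This property is preserved by direct sums, tensor products, duals, and pullback along homomorphisms of reductive groups. It is also preserved by direct summands, since idempotents extend.

Every algebraic representation $W$ of $G$ over $\Qp$ gives a representation $W_L$ which extends: one twists $W$ by the universal $G$-bundle.

\subsection{Essentially algebraic representations extend}

\subsubsection{The case where $G_{\der}$ is simply connected}
\label{sec-exist-sc}
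Put $T_1:=G/G_{\der}$. By Kneser's theorem \cite[Theorem 6.4]{PR94}, we have $T_1(\Qp)=G(\Qp)/G_{\der}(\Qp)$. Since $\Bun^\circ_{T_1}=[*/T_1(\Qp)]$, every representation which is trivial on $G_{\der}(\Qp)$ extends.

Let $\Pi$ be essentially algebraic. Choose an algebraic representation $W$ of $G$ over $\Qp$ which contains, over $\overline L$, every irreducible constituent of $\Pi|_{G_{\der}}$. Put:
$$
M:=(W_L^\vee\otimes\Pi)^{G_{\der}(\Qp)}.
$$
By complete reducibility, $M$ has a canonical complement in $W_L^\vee\otimes\Pi$, namely the span of the vectors $gv-v$ with $g\in G_{\der}(\Qp)$. Both summands are stable under $G(\Qp)$, and under Frobenius in the case of isocrystals. So we have morphisms of representations:
$$
\Pi\to W_L\otimes W_L^\vee\otimes\Pi\to W_L\otimes M\to\Pi,
$$
given by coevaluation, projection and evaluation. Let $U$ be an irreducible constituent of $\Pi|_{G_{\der}}$ over $\overline L$, and let $a>0$ be its multiplicity in $W$. On the $U$-isotypic part of $\Pi$, the composition is multiplication by $a/\dim U$. Hence it is an automorphism, and $\Pi$ is a direct summand of $W_L\otimes M$. By \S\ref{sec-closure}, $\Pi$ extends.

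\subsubsection{The general case} Choose a $z$-extension \cite[Proposition 3.1]{MS82}, that is, a central extension
$$
1\to T_2\to\widetilde G\to G\to1
$$
in which $T_2$ is an induced torus and $\widetilde G_{\der}=G_{\scn}$. The map $\Bun_{\widetilde G}\to\Bun_G$ is surjective \cite[Lemma III.2.10]{FS21}, so it is a $\Bun_{T_2}$-torsor. On connected components, it gives the sequence:
$$
0\to X_*(T_2)_{\op{Gal}}\to\pi_1(\widetilde G)_{\op{Gal}}\to\pi_1(G)_{\op{Gal}}\to0.
$$
This is exact on the left because the kernel is torsion, while $X_*(T_2)_{\op{Gal}}$ is torsion-free. Therefore $\Bun^\circ_{\widetilde G}\to\Bun^\circ_G$ is a gerbe banded by $T_2(\Qp)$.

Let $\Pi$ be an essentially algebraic representation of $G(\Qp)$. By \S\ref{sec-exist-sc}, its pullback to $\widetilde G(\Qp)$ extends to an object of $\cC(\Bun^\circ_{\widetilde G})$. Each element of $T_2(\Qp)$ acts on this object by an automorphism which is trivial on the semistable locus, and hence trivial. So the object descends to $\Bun_G^\circ$, where it extends $\Pi$.

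\subsection{Representations which extend are essentially algebraic}

\subsubsection{} Restriction to $\infty$ sends an isocrystal $\Pi$ to $\Pi\otimes_{\bQp}C$. Since $G_{\scn}(\Qp)$ is Zariski dense in $G_{\scn}$, essential algebraicity can be tested after this extension of scalars. So we may assume that $\cC(Y)=\Vect(Y_C)$. After pulling back to $\Bun_{G_{\scn}}$, we may also assume that $G$ is semisimple and simply connected. Then $\Bun_G$ is connected.

Let $\Pi$ be a representation which extends. Being continuous and finite-dimensional, it is locally analytic. The resulting action of $\mathfrak g:=\op{Lie}(G)$ integrates to $G_C$. We obtain a decomposition of $G(\Qp)$-representations:
$$
\Pi=\bigoplus_UU\otimes M_U,\qquad M_U:=(U^\vee\otimes\Pi)^{\mathfrak g},
$$
where $U$ runs over the irreducible algebraic representations of $G_C$. Each $M_U$ has open kernel. It is a direct summand of $U^\vee\otimes\Pi$, with complement $\mathfrak g\cdot(U^\vee\otimes\Pi)$. Since $U$ extends by \S\ref{sec-exist-sc}, so does $M_U$. It remains to prove the following.

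\begin{lem}
\label{lem-smooth}
Suppose $G$ is semisimple and simply connected. If a representation $M$ of $G(\Qp)$ has open kernel and extends, then $G(\Qp)$ acts trivially on $M$.
\end{lem}

This is closely related to the connectedness of local Shimura varieties at infinite level, for which see \cite{GLX22}. We give a direct argument.

\subsubsection{} By pulling back to the simple factors, we may assume that $G=\op{Res}_{F/\Qp}G'$ with $G'$ absolutely almost simple. If $G'$ is isotropic, then every proper normal subgroup of $G'(F)$ is central \cite[Theorems 7.1 and 7.6]{PR94}, and the lemma is clear.

Otherwise, $G'=\SL_1(\Delta)$ for a central division algebra $\Delta$ over $F$ \cite[Theorem 6.5]{PR94}. Let $K$ be the kernel of $M$. The quotient $Q:=G(\Qp)/K$ is finite, and we must show that it is trivial.

The algebra of functions on $Q$ is a direct summand of a sum of tensor powers of $M$. So it extends to a vector bundle $\mathcal A$ on $\Bun_{G,C}$. By full faithfulness, its commutative algebra structure, the action of $Q$ by right translation, and the isomorphism $\mathcal A\otimes\mathcal A\cong\prod_Q\mathcal A$ all extend. Thus $\mathcal A$ defines a $Q$-torsor
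$$
\mathcal P\to\Bun_{G,C},
$$
whose restriction to the semistable locus is $[\Spd C/K]\to[\Spd C/G(\Qp)]$.

\subsubsection{A Hecke correspondence} Work on the curve $X_S\otimes_{\Qp}F$. There are coprime integers $0<d<n$ such that $\Delta$ is the endomorphism algebra of the stable bundle $\cO(d/n)$. An embedding $F\subset C$ defines a divisor $\infty_F$ of degree one, and we fix an isomorphism $\det\cO(d/n)\cong\cO(d\infty_F)$ over $\Spd C$. By twisting, $\Bun_{G,C}$ becomes the stack of rank $n$ bundles $\cE$ with an isomorphism $\det\cE\cong\cO(d\infty_F)$.

Let $\mathcal H$ classify such a bundle together with a subsheaf $\cE'\subset\cE$, for which $\cE/\cE'$ is a vector bundle of rank $d$ on $\infty_F$. Then $\det\cE'$ is trivialized. With $G^*:=\op{Res}_{F/\Qp}\SL_n$, we obtain a correspondence:
$$
\Bun_{G,C}\xleftarrow{\ q\ }\mathcal H\xrightarrow{\ q'\ }\Bun_{G^*,C}.
$$
Both maps are v-locally trivial fibrations in Grassmannians, so they are cohomologically smooth. Let $\Omega\subset\mathcal H$ be the open substack where both $\cE$ and $\cE'$ are semistable. We describe $q^*\mathcal P|_\Omega$ in two ways.

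\smallskip

\textbf{Step 1:} it is a trivial torsor. The locus where $\cE'$ is semistable is the quotient of a Grassmannian over $C$ by $\SL_n(F)$. By rigid GAGA, the Grassmannian is connected and has no nontrivial finite \'etale covers. Hence every $Q$-torsor on the quotient comes from a homomorphism $\SL_n(F)\to Q$. Any such homomorphism is trivial.

\smallskip

\textbf{Step 2:} it is connected. Let $V$ be the fiber of $\cO(d/n)$ at $\infty_F$, so that $\Delta\otimes_FC=\op{End}(V)$. Let $\op{Grass}(V)$ be the Grassmannian of its $d$-dimensional quotients. Over the locus where $\cE$ is semistable, the total space of $q^*\mathcal P$ is $[K\backslash\op{Grass}(V)]$.

An orbit map $\GL(V)\to\op{Grass}(V)$ gives a cohomologically smooth surjection onto this stack from the connected diamond $Y:=K\backslash\GL(V)^{\mathrm{an}}$. Through $q'$, the diamond $Y$ is a chart for $\Bun_{G^*,C}$. By Lemma \ref{lem-connected}, its semistable locus is nonempty and connected. This locus surjects onto $q^*\mathcal P|_\Omega$.

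\smallskip

A trivial $Q$-torsor can be nonempty and connected only if $Q$ is trivial. This proves Lemma \ref{lem-smooth}. \qed(Theorem \ref{thm-main})

\subsection{Line bundles and morphisms}

\subsubsection{Proof of Corollary \ref{corx-pic}} A character is essentially algebraic if and only if it is trivial on $G_{\scn}(\Qp)$. This gives the first assertion. If $G=G_{\scn}$, then $\Bun_G=\Bun_G^\circ$. Since $G(\Qp)$ is Zariski dense, its essentially algebraic representations over $C$ then form the category $\op{Rep}(G_C)$. The functor in the corollary, followed by restriction to the trivial bundle, is the identity of this category. \qed

\subsubsection{Proof of Theorem \ref{thmx-maps}} A morphism $Y\to\Bun_H$ is an exact, $\Qp$-linear tensor functor $\op{Rep}(H)\to\Bun_{\FF}(Y)$. Exactness is automatic, because $\op{Rep}(H)$ is semisimple. For $Y=[*/G(\Qp)]$, such a functor amounts to an $H$-isocrystal $b$ and a continuous homomorphism $f:G(\Qp)\to H_b(\Qp)$. By Theorem \ref{thm-main}, morphisms from $\Bun_G^\circ$ form the full subgroupoid where $W\otimes\bQp$ is essentially algebraic for every $W\in\op{Rep}(H)$.

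This condition certainly holds if $f$ is algebraic on $G_{\scn}$. Conversely, suppose that it holds. The differential of $f$ integrates to a homomorphism of $\Qp$-groups $\phi:G_{\scn}\to H_b$, which agrees with $f$ on an open subgroup of $G_{\scn}(\Qp)$. Take $W$ faithful. Then $f$ and $\phi$ define two algebraic actions of $G_{\scn}$ on $W\otimes\bQp$, which agree on a Zariski dense subgroup. So $f=\phi$ on all of $G_{\scn}(\Qp)$. This proves the first assertion.

Now let $G$ and $H$ be semisimple and simply connected. By Lemma \ref{lem-connected}, the trivial bundle is the only open point of $\Bun_G$, and likewise for $\Bun_H$. An isomorphism $\Bun_G\xrightarrow{\sim}\Bun_H$ preserves this point, so it corresponds to a pair $(b,f)$ with $b$ trivial. Thus it is induced by a homomorphism $G\to H$, unique up to conjugation by $H(\Qp)$. The same applies to its inverse. The two compositions of these homomorphisms are inner automorphisms, so both are isomorphisms. \qed

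\end{document}
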